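\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bb}{\mathbf b}
\newcommand{\zero}{\mathbf 0}
\newcommand{\binf}{\boldsymbol\infty}
\newcommand{\Lr}{\Lambda_{\mathrm r}}
\newcommand{\Lur}{\Lambda_{\mathrm{ur}}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fj}{\mathfrak j}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
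\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Intersecting limit sets and Furstenberg's problem]{Intersecting limit sets of Kleinian groups and Furstenberg's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large, in dimension, the intersection of the uniformly radial limit sets of finitely many Kleinian groups can be when the groups are moved by arbitrary M\"obius transformations. The answer exceeds the value predicted by transversality only if the groups share a subgroup or have non-elementary subgroups preserving subspheres. This proves a Kleinian analogue of Furstenberg's intersection conjecture in every finite dimension. We assume neither an ambient discrete group nor any arithmetic condition.
\end{abstract}
\maketitle

Throughout, $2\leq d<\infty$, and $\bH^d$ is the upper half-space model of real hyperbolic space, with boundary $\partial\bH^d=\R^{d-1}\cup\{\infty\}$ and base point $\bb=(0,\ldots,0,1)$. We call any discrete subgroup $G\leq\Isom(\bH^d)$ a \textsf{Kleinian group}, or a \textsf{Fuchsian group} if $d=2$. It need not be finitely generated, torsion-free or orientation-preserving. Its \textsf{limit set} $\Lambda(G)$ consists of the accumulation points of the orbit $G\bb$, and $G$ is \textsf{non-elementary} if this set is infinite.

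A point $\xi$ belongs to the \textsf{radial limit set} $\Lr(G)$ if the ray $[\bb,\xi)$ comes within a fixed distance of $G\bb$ at arbitrarily large times. Asking the ray to remain within that distance gives the \textsf{uniformly radial limit set}
\[
\Lur(G):=\bigcup_{\rho>0}\Lambda_\rho(G),\qquad
\Lambda_\rho(G):=\{\xi:\dist(w,G\bb)\leq\rho\text{ for all }w\in[\bb,\xi)\}.
\]
If $G$ is convex cocompact, then $\Lambda(G)=\Lambda_\rho(G)$ for some $\rho$. The \textsf{Poincar\'e exponent} of $G$ is
\[
\delta(G):=\limsup_{T\to\infty}\frac1T\log\#\{g\in G:\dist(\bb,g\bb)\leq T\}.
\]
By the theorem of Bishop and Jones (\cite{BJ}; see \cite[Theorem 1.2.1]{DSU} for general $d$), every non-elementary Kleinian group satisfies $\dim_H\Lur(G)=\dim_H\Lr(G)=\delta(G)$.

A line of work going back to Maskit \cite{Maskit} shows that limit sets of subgroups of one Kleinian group tend to meet only for an algebraic reason; see \cite{Susskind,SS,Anderson}. Susskind asked whether two such subgroups always satisfy $\Lr(G_1)\cap\Lr(G_2)\subseteq\Lambda(G_1\cap G_2)$. Das and Simmons \cite{DS} gave a counterexample. They went on to ask how large the intersection can be when $G_1\cap G_2$ is trivial, and whether positive Hausdorff dimension would restore the inclusion. For uniformly radial points the matter is settled by the following result (\cite[Proposition 1]{Anderson}, in the form given in \cite{DS}).

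\begin{theorem}[Anderson]
If $G_1$ and $G_2$ are non-elementary subgroups of one Kleinian group, then $\Lr(G_1)\cap\Lur(G_2)\subseteq\Lr(G_1\cap G_2)$.
\end{theorem}

The proof is a pigeonhole argument in the ambient discrete group. Without that group, limit sets also meet by accident, as all large sets do (\cite{Kahane}; \cite[Chapter 13]{Mattila}).

\begin{theorem}[Kahane, Mattila]\label{thm:KM}
Let $A,A'\subseteq\R^k$ be Borel sets with $\dim_HA+\dim_HA'>k$, and let $\epsilon>0$. Then there is a similarity $g$ of $\R^k$ such that
\[
\dim_H(A\cap gA')\geq\dim_HA+\dim_HA'-k-\epsilon.
\]
\end{theorem}

For arbitrary Kleinian groups the question is therefore whether an intersection that is \emph{larger than this} must have an algebraic reason. For closed sets invariant under multiplication by two multiplicatively independent integers, Furstenberg \cite{Furstenberg} conjectured that no such excess occurs. This was proved by Shmerkin \cite{Shmerkin} and by Wu \cite{Wu}, who proposed extending it to nonlinear attractors. Another proof was given by Austin \cite{Austin}. Corso and Shmerkin \cite{CS} treated higher dimensions, and Shmerkin and Usuki \cite{SU} have recently obtained such bounds for non-homogeneous Cantor sets. For Kleinian groups, Dufloux \cite{Dufloux} studied projections and typical slices of Patterson--Sullivan measures.

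We answer the question for any number of Kleinian groups. Let $1\leq k\leq d-1$. We say that a group $F\leq\Isom(\bH^{k+1})$ \textsf{occurs in} $G$ if there is an isometric embedding $\iota:\bH^{k+1}\to\bH^d$ such that for every $f\in F$ some $g\in G$ satisfies $g\circ\iota=\iota\circ f$. Such an $F$ is discrete. When $k=d-1$, the definition says that $F$ is conjugate to a subgroup of $G$.

Given Kleinian groups $G_1,\ldots,G_m$ and a non-empty set $\alpha\subseteq\{1,\ldots,m\}$, let $\delta_k(\alpha)\in[0,k]$ be the supremum of $\delta(F)$ over all non-elementary $F\leq\Isom(\bH^{k+1})$ that occur in $G_i$ for every $i\in\alpha$. If there is no such $F$, let $\delta_k(\alpha)=0$. Put
\begin{equation}\label{eq:Delta}
\Delta:=\max\Big(\min_{\alpha\in\pi}k_\alpha-\sum_{\alpha\in\pi}\big(k_\alpha-\delta_{k_\alpha}(\alpha)\big)\Big),
\end{equation}
where the maximum is over all partitions $\pi$ of $\{1,\ldots,m\}$ and all integers $1\leq k_\alpha\leq d-1$. Each term describes a configuration. Groups in the same part are superimposed along a shared subgroup, different parts are put in general position, and codimensions add. The partition with one part shows that $\Delta\geq0$.

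\begin{theorem}\label{thm:main}
For all Kleinian groups $G_1,\ldots,G_m\leq\Isom(\bH^d)$,
\[
\sup_{g_1,\ldots,g_m\in\Isom(\bH^d)}\ \dim_H\bigcap_{i=1}^mg_i\Lur(G_i)=\Delta,
\]
and the same holds for packing dimension. Moreover, the upper bound is uniform. For every $\rho>0$ and $s>\Delta$ there is $C>0$ such that
\begin{equation}\label{eq:uniform}
\#E\leq C\,(\diam(E)/r)^s
\end{equation}
for all $g_1,\ldots,g_m$, all $r>0$, and all finite $r$-separated sets $E\subseteq\R^{d-1}\cap\bigcap_ig_i\Lambda_\rho(G_i)$ with at least two points.
\end{theorem}

Here the empty set has dimension zero. For convex cocompact groups the theorem concerns the full limit sets, and \eqref{eq:uniform} shows that it also holds for box and Assouad dimension. Our first corollary is a limit set intersection theorem with no ambient group. When $\delta(G_1)+\delta(G_2)\leq1$, it says that positive dimension already forces a shared subgroup.

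\begin{corollary}\label{cor:two}
Let $G_1,G_2$ be Kleinian groups, and suppose that
\[
\dim_H\big(\Lur(G_1)\cap\Lur(G_2)\big)>s\geq\max\big(0,\delta(G_1)+\delta(G_2)-1\big).
\]
Then a non-elementary group $F$ with $\delta(F)>s$ occurs in both $G_1$ and $G_2$. In particular, if $d=2$, then $G_1\cap gG_2g^{-1}$ is non-elementary and has exponent greater than $s$ for some $g\in\Isom(\bH^2)$.
\end{corollary}
\begin{proof}
We have $\Delta>s$, while the terms of \eqref{eq:Delta} with two parts are at most $\delta(G_1)+\delta(G_2)-1$.
\end{proof}

The second is the counterpart of Furstenberg's conjecture.

\begin{corollary}
Suppose that no non-elementary subgroup of any $G_i$ preserves a proper subsphere of $\partial\bH^d$, and that $G_i\cap gG_jg^{-1}$ is elementary for all $i\neq j$ and all $g\in\Isom(\bH^d)$. Then for every choice of $g_1,\ldots,g_m$,
\[
\dim_H\bigcap_{i=1}^mg_i\Lur(G_i)\leq\max\Big(0,\sum_{i=1}^m\delta(G_i)-(m-1)(d-1)\Big).
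\]
\end{corollary}
\begin{proof}
A term of \eqref{eq:Delta} is at most $\delta_{k_\alpha}(\alpha)$ for each of its parts $\alpha$. So in a positive term all parts are singletons and all $k_\alpha$ equal $d-1$.
\end{proof}

The lower bound in Theorem \ref{thm:main} follows from known results.

\begin{proof}[Proof of the lower bound]
We may assume that $\Delta>0$. Take a maximizing term in \eqref{eq:Delta}, let $k=\min_\alpha k_\alpha$, and let $\epsilon>0$ be small. For each $\alpha$, choose a non-elementary $F_\alpha\leq\Isom(\bH^{k_\alpha+1})$ that occurs in all $G_i$, $i\in\alpha$, and has $\delta(F_\alpha)>\delta_{k_\alpha}(\alpha)-\epsilon$. By the Bishop--Jones theorem and Theorem \ref{thm:KM}, some similar copy of $\Lur(F_\alpha)$ meets $\R^k\subseteq\R^{k_\alpha}$ in a Borel set $E_\alpha$ with
\[
\dim_HE_\alpha\geq k-\big(k_\alpha-\delta_{k_\alpha}(\alpha)\big)-2\epsilon.
\]
For each $i\in\alpha$, the set $E_\alpha$ lies in a M\"obius image of $\Lur(G_i)$. Applying Theorem \ref{thm:KM} repeatedly in $\R^k$, we find similar copies of the sets $E_\alpha$ whose intersection has dimension at least $\Delta-3m\epsilon$. Similarities of $\R^k$ extend to isometries of $\bH^d$, so the bound follows.
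\end{proof}

Since $\bigcap_ig_i\Lur(G_i)$ is a countable union of sets $\bigcap_ig_i\Lambda_\rho(G_i)$, it remains to prove \eqref{eq:uniform}. \emph{We fix $\rho>0$ and $s>\Delta$, and suppose that \eqref{eq:uniform} fails for every $C$.}

The first and last steps of the argument follow Furstenberg \cite{Furstenberg}; see also \cite{Wu,Austin}. We magnify large intersections to obtain a stationary process, and at the end we show that large slices in many directions through a point require a large ambient set. In those papers the many directions come from an irrational rotation. Here they come from commutators of stable and unstable displacements (Lemma \ref{lem:spread}). The subgroups in \eqref{eq:Delta} appear because a certain random subspace has dimension zero, which forces it to take only countably many values (Lemma \ref{lem:atomic}).

\medskip
\noindent{\bf A stationary process.}
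Let $L=\Isom(\bH^d)^m$ and $G=G_1\times\cdots\times G_m\leq L$. A superscript $(i)$ denotes the $i$th coordinate. The group $L$ acts on $(\partial\bH^d)^m$, which we regard as a product of unit spheres in $(\R^d)^m$ when measuring distances. Write $\zero=(0,\ldots,0)$ and $\binf=(\infty,\ldots,\infty)$.

Let $N^+\leq L$ consist of the tuples of translations, and let $U\leq N^+$ consist of those whose $m$ translations are equal. Let $N^-$ be the conjugate of $N^+$ by inversion in the unit sphere, and let $Z$ consist of the tuples of linear similarities. The Lie algebra of $L$ is graded as $\mathfrak l=\fn^-\oplus\mathfrak z\oplus\fn^+$. We use the letter $p$ for elements of $\fn^-$ and $q$ for elements of $\fn^+$.

Let $K\subseteq L$ be the compact set of those $x$ with $\dist(\bb,x^{(i)}\bb)\leq\rho+3$ for all $i$. Write $K$ as a finite union of closed sets, called \textsf{cells}, so small that for $x,x'$ in one cell
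\begin{equation}\label{eq:factor}
x^{-1}x'=e^pze^q=e^{q'}z'e^{p'},
\end{equation}
where $p,p',q,q'$ have norm at most $1$ and $z,z'$ lie in a fixed compact subset of $Z$. Both factorizations are unique.

Let $\lambda\geq2$ be an integer to be chosen shortly, put $\tau=\log\lambda$, and let $a\in Z$ act by $\xi\mapsto\xi/\lambda$ in every coordinate. Then $a$ is central in $Z$, and
\[
a^{-1}e^qa=e^{\lambda q},\qquad a^{-1}e^pa=e^{p/\lambda}.
\]
A \textsf{trajectory} is a sequence $X=(x_t,\gamma_t,c_t)_{t\in\Z}$ in which $c_t$ is a cell, $x_t\in c_t$, $\gamma_t\in G$, and
\[
x_{t-1}a=\gamma_tx_t.
\]
Since $G$ is discrete, the \textsf{symbols} $\omega_t=(c_{t-1},\gamma_t,c_t)$ belong to a finite alphabet. The trajectories form a compact space on which the shift acts. We write $\omega_j^n=(\omega_j,\ldots,\omega_n)$ and $\theta_n=\gamma_1\cdots\gamma_n$, so that $x_0a^n=\theta_nx_n$.

\begin{lemma}\label{lem:basic}
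\begin{enumerate}
\item[(i)] Let $l,n\geq0$ with $l+n\geq1$. If $X$ and $X'$ have the same word $\omega_{1-l}^n$, then in the factorizations \eqref{eq:factor} of $x_0^{-1}x_0'$ we have $|p|,|p'|\leq\lambda^{-l}$ and $|q|,|q'|\leq\lambda^{-n}$. In particular, this word determines $x_0(\zero)$ up to $O(\lambda^{-n})$ and $x_0(\binf)$ up to $O(\lambda^{-l})$.
\item[(ii)] There is $C_0>0$, independent of $\lambda$, such that each value of $\theta_n$ is compatible with at most $e^{C_0n}$ words $\omega_1^n$.
\item[(iii)] Given either $x_0^{(i)}$ or $x_n^{(i)}$, there are $O(1)$ possibilities for $\theta_n^{(i)}$. Given $x_0U$ and one coordinate $\theta_n^{(i)}$, there are $O(1)$ possibilities for $\theta_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), apply \eqref{eq:factor} to $x_t^{-1}x_t'=a^{-t}x_0^{-1}x_0'a^t$ with $t=-l$ and $t=n$.

For (ii), suppose that $\theta_n=\theta_n'$. In each coordinate, the geodesics $t\mapsto x_0a^t\bb$ and $t\mapsto x_0'a^t\bb$ are within $2(\rho+3)$ of each other at $t=0$ and $t=n$. By convexity the same holds in between. So for $0\leq t\leq n$ the element $\theta_t^{-1}\theta_t'$ lies in a finite set independent of $\lambda$. The number of cells is also independent of $\lambda$.

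The first claim of (iii) follows from $\theta_n=x_0a^nx_n^{-1}$ and discreteness. For the second, let $x_0'=x_0e^v$ with $e^v\in U$. Then $e^{\lambda^nv}=x_n^{-1}\theta_n^{-1}\theta_n'x_n'$. If $\theta_n$ and $\theta_n'$ agree in one coordinate, then that coordinate of $\lambda^nv$ is bounded. All coordinates of $v$ are equal, so $\theta_n^{-1}\theta_n'$ is bounded.
\end{proof}

We now fix $\lambda$ so large that
\begin{equation}\label{eq:lambda}
s\tau>\Delta\tau+C_0.
\end{equation}
Implied constants may depend on $\lambda$ from here on. Define $\sigma$-algebras
\[
\cP_t=\sigma(\omega_{-\infty}^t,\,x_tN^+),\qquad
\cU_t=\sigma(\omega_{-\infty}^t,\,x_tU),\qquad
\cF_t=\sigma(\omega_{t+1}^\infty,\,x_tN^-).
\]
Then $\cP_t\subseteq\cU_t$. Since $a$ normalizes $N^\pm$ and $U$, adjoining $\omega_{t+1}$ turns $\cP_t$ into $\cP_{t+1}$, $\cU_t$ into $\cU_{t+1}$, and $\cF_{t+1}$ into $\cF_t$. We write $H$ for Shannon entropy and $I$ for mutual information, with natural logarithms.

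\begin{lemma}\label{lem:measure}
There is an ergodic shift-invariant probability measure on trajectories for which $h_U:=H(\omega_1\mid\cU_0)\geq s\tau$.
\end{lemma}
\begin{proof}
We may compose all the $g_i$ with one similarity. So the failure of \eqref{eq:uniform} gives, for arbitrarily large $n$, an element $g=(g_1,\ldots,g_m)\in L$ and a $\lambda^{-n}$-separated set $E\subseteq\bigcap_ig_i\Lambda_\rho(G_i)$ with $\diam E=1$ and $\#E\geq\lambda^{sn}$.

For $\xi\in E$, pick $\xi'\in E$ with $|\xi-\xi'|\geq1/2$. The vertical ray from $(\xi,1)$ to $\xi$ stays within distance $2$ of the geodesic joining $\xi$ to $\xi'$. That geodesic stays within distance $1$ of $[g_i\bb,\xi)\cup[g_i\bb,\xi')$. Hence the vertical ray stays within $\rho+3$ of $g_iG_i\bb$. If $u_\xi\in U$ is translation by $\xi$, we can therefore write
\[
g^{-1}u_\xi a^t=\Theta_tx_t,\qquad\Theta_t\in G,\quad x_t\in K\qquad(t\geq0).
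\]
Setting $\gamma_t=\Theta_{t-1}^{-1}\Theta_t$ and choosing cells, we get a one-sided trajectory.

Let $\xi$ be uniformly distributed in $E$. The element $\Theta_0$ takes $O(1)$ values, and each value of $\Theta_n$ comes from $O(1)$ points $\xi$. Thus $H(\omega_1^n\mid\Theta_0)\geq s\tau n-O(1)$. The coset $x_tU=\Theta_t^{-1}g^{-1}a^tU$ is a function of $\Theta_0$ and $\omega_1^t$. By the chain rule, for each fixed $l$,
\[
\sum_{t=l}^{n-1}H(\omega_{t+1}\mid\omega_{t-l+1}^t,\,x_tU)\geq s\tau n-O_l(1).
\]
Average the law of the trajectory over its first $n$ shifts, pass to a weak limit as $n\to\infty$, and extend the resulting invariant measure to two-sided trajectories. Let $\mathcal Q$ be a finite partition of $L/U$ whose boundaries are null for the limiting law of $x_0U$. Conditional entropy of finite-valued variables is a continuous concave function of their joint law. So in the limit $H(\omega_1\mid\omega_{1-l}^0,\mathcal Q(x_0U))\geq s\tau$. Refining $\mathcal Q$ and letting $l\to\infty$ gives $H(\omega_1\mid\cU_0)\geq s\tau$.

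Two trajectories with the same $\omega_{-\infty}^0$ and $x_0U$ are asymptotic in negative time. Hence backward ergodic averages of continuous functions are $\cU_0$-measurable, and $\cU_0$ contains the invariant sets modulo null sets. It follows that $H(\omega_1\mid\cU_0)$ is the average of its values over the ergodic components. One of these components is as required.
\end{proof}

From now on $X$ is a random trajectory with this law, and $h$ is the entropy rate of the process $(\omega_t)$. By \eqref{eq:lambda} we have $h_U>C_0$.

A \textsf{copy of $X$ over} a $\sigma$-algebra $\mathcal A$ is a trajectory $X'$ such that $X$ and $X'$ are conditionally independent and identically distributed given $\mathcal A$. For a point $w$ of a Euclidean space, $[w]_n$ denotes the cube containing $w$ in the standard grid of side $\lambda^{-n}$. We apply this notation to matrices, and to linear subspaces by identifying them with orthogonal projections.

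The next lemma is a simple case of the theorem of Ledrappier and Young \cite{LY} that neutral directions carry no entropy.

\begin{lemma}\label{lem:entropy}
We have $H(\omega_1\mid\cP_0)=H(\omega_0\mid\cF_0)=h$. Consequently
\begin{equation}\label{eq:eta}
\eta(n):=H(\omega_1^n)-nh=I(\omega_1^n;\cP_0)=I(\omega_1^n;\cF_n)=o(n),
\end{equation}
and for every fixed $l$,
\begin{equation}\label{eq:forget}
I(\omega_{n+1}^{n+l};\cP_n\mid\omega_1^n)\to0,\qquad I(\omega_{1-l}^0;\cF_0\mid\omega_1^n)\to0\qquad(n\to\infty).
\end{equation}
\end{lemma}
\begin{proof}
Choose, as a Borel function of $\omega_{-\infty}^0$, a value $x_0^*$ of $x_0$ that is compatible with these symbols. By Lemma \ref{lem:basic}(i), $x_0N^+=x_0^*z_0N^+$ for a bounded $z_0\in Z$, and $\cP_0=\sigma(\omega_{-\infty}^0,z_0)$. Define $x_t^*$ and $z_t$ by shifting. Since
\[
(x_n^*)^{-1}\theta_n^{-1}x_0^*a^n\in z_nz_0^{-1}N^+,
\]
the bounded element $z_nz_0^{-1}$ is a function of $\omega_{-\infty}^n$. Hence $H([z_n]_j\mid\omega_{-\infty}^n,[z_0]_j)=O(1)$, uniformly in $n$ and $j$. The stationary process $(\omega_{(t-1)n+1}^{tn},[z_{tn}]_j)_{t\in\Z}$ has entropy rate at least $nh$, so
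\[
nh\leq H(\omega_1^n\mid\omega_{-\infty}^0,[z_0]_j)+O(1).
\]
Letting $j\to\infty$ gives $nh\leq nH(\omega_1\mid\cP_0)+O(1)$. Thus $H(\omega_1\mid\cP_0)\geq h$, and the reverse inequality is clear. The statement for $\cF_0$ follows by reversing time. The consequences follow from the chain rule, since $H(\omega_1^n)/n\to h$ and $H(\omega_1^{n+l})-H(\omega_1^n)\to lh$.
\end{proof}

\noindent{\bf The algebraic structure.}
If $X'$ is a copy of $X$ over $\cP_t$, then $x_t'=x_te^q$ with $|q|\leq1$. Let $\nu_t^+$ be the conditional law of $q$ given $X$. It is a random measure on $\fn^+$ whose support almost surely contains $0$. Define $\nu_t^-$ on $\fn^-$ in the same way, using $\cF_t$.

The group $L$ acts linearly on $(\R^{d,1})^{\otimes m}$. A point $\xi\in(\partial\bH^d)^m$ determines a line $\ell(\xi)$ in this space, namely the tensor product of the null lines representing its coordinates. Let $W^\pm$ be the linear span of $\supp\nu_0^\pm$, and let
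\[
V^+=\sum_{q\in\supp\nu_0^+}\ell(e^q\zero),\qquad V^-=\sum_{p\in\supp\nu_0^-}\ell(e^p\binf).
\]
Fix a non-zero $f\in\ell(\zero)$. The action of $a$ is diagonalizable with positive eigenvalues. In the expansion $e^qf=f+qf+\frac12q^2f+\cdots$, the term $q^jf$ has eigenvalue $\lambda^{m-j}$, and the map $q\mapsto qf$ is injective.

\begin{lemma}\label{lem:spans}
\begin{enumerate}
\item[(i)] The spaces $V^\pm$ and $W^\pm$ are non-random, and $aV^\pm=V^\pm$. For $q\in\fn^+$,
\begin{equation}\label{eq:test}
e^qf\in V^+\quad\Longrightarrow\quad qf\in V^+\quad\Longleftrightarrow\quad q\in W^+.
\end{equation}
\item[(ii)] The subspace $y_t:=x_tV^+$ is $\cP_t$-measurable, $y_{t-1}=\gamma_ty_t$, and $H([y_0]_n)=o(n)$.
\item[(iii)] The Lie algebra $\fs$ generated by $W^+$ and $W^-$ preserves $V^\pm$, and $\fs\cap\fn^\pm=W^\pm$.
\end{enumerate}
\end{lemma}
\begin{proof}
We treat $V^+$ and $W^+$. The argument does not involve $U$, so it applies to $V^-$ and $W^-$ after reversing time.

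(i) Let $V_t$ be the space defined like $V^+$, but from $\nu_t^+$. Then $x_0a^tV_t$ is the span of the support of the conditional law of $\ell(x_0\zero)$ given $\cP_t$. Since $\cP_0\subseteq\cP_1$, we have $aV_1\subseteq V_0$ almost surely. Equality holds because the two dimensions have the same law. Thus $V_t=a^{-t}V_0$, and this sequence converges in the Grassmannian because the eigenvalues of $a$ are positive. A convergent stationary sequence is constant in $t$. So $V_0$ is $a$-invariant, and it is non-random by ergodicity. Its $\lambda^{m-1}$-eigenspace is $W^+f$, which gives the remaining claims.

(ii) The first two claims follow from the proof of (i). Let $\epsilon>0$, and take $N$ conditionally independent copies of $X$ over $\cP_0$. Their lines $\ell(x_0\zero)$ lie in $y_0$. For suitable $N$ and $c>0$, with probability at least $1-\epsilon$ some $\dim V^+$ of these lines have unit vectors whose exterior product has norm at least $c$. Let $\Omega_n$ be the list of the words $\omega_1^n$ of the $N$ copies. On the event just described, $\Omega_n$ and the indices of the chosen lines determine $y_0$ up to $O_\epsilon(\lambda^{-n})$, by Lemma \ref{lem:basic}(i). Therefore
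\[
H([y_0]_n)\leq I(\Omega_n;\cP_0)+H([y_0]_n\mid\Omega_n)\leq N\eta(n)+O_\epsilon(1)+O(\epsilon n).
\]
Now use \eqref{eq:eta} and let $\epsilon\to0$.

(iii) A copy over $\cP_0$ has the same $y_0$. So $e^qV^+=V^+$ for $\nu_0^+$-almost every $q$. As $q$ is nilpotent, $qV^+\subseteq V^+$. Thus $W^+$ preserves $V^+$.

Suppose that $W^-$ does not. Let $X'$ be a copy of $X$ over $\cF_{-n}$. Then $x_0'=x_0\exp(\lambda^{-n}p)$, where the law of $p$ is independent of $n$ and $pV^+\not\subseteq V^+$ with positive probability. So there is $c>0$ such that, for all large $n$,
\[
\mathbb P\big(c\lambda^{-n}\leq|y_0-y_0'|\leq c^{-1}\lambda^{-n}\big)\geq c.
\]
Translate all the grids by one vector chosen uniformly from the unit cube. This changes $H([y_0]_n)$ by $O(1)$. If $l$ is large in terms of $c$, then on the displayed event $[y_0]_{n+l}\neq[y_0']_{n+l}$, while $[y_0]_{n-l}=[y_0']_{n-l}$ for at least half of the translations.

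For independent, identically distributed pairs $(A,B)$ and $(A',B')$ of discrete variables, the inequality $-\log u\geq1-u$ gives $H(A\mid B)\geq\mathbb P(A\neq A',B=B')$. Apply this conditionally on $\cF_{-n}$. We find that $H([y_0]_{n+l}\mid[y_0]_{n-l})$, averaged over translations, is at least $c/2$ for all large $n$. Summing along a progression of step $2l$ contradicts (ii).

Hence $\fs$ preserves $V^+$. If $q\in\fs\cap\fn^+$, then $qf\in V^+$, and so $q\in W^+$ by \eqref{eq:test}.
\end{proof}

Let $S\leq L$ be the connected subgroup with Lie algebra $\fs$. Let $R\leq L$ be the stabilizer of $V^+$, with Lie algebra $\mathfrak r$. By Lemma \ref{lem:spans}, $V^+$ is the span of $Sf$, and
\[
\fs=W^-\oplus\fj\oplus W^+,\qquad\fj:=\operatorname{span}\{[p,q]:p\in W^-,\ q\in W^+\}.
\]

\begin{lemma}\label{lem:structure}
\begin{enumerate}
\item[(i)] If $X'$ is a copy of $X$ over $\cU_0$ and $x_0'=x_0e^v$, then $v\in W^+\setminus\{0\}$ almost surely.
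\item[(ii)] There are a partition $\pi$ of $\{1,\ldots,m\}$, integers $1\leq k_\alpha\leq d-1$, and linear conformal embeddings $A_i:\R^{k_\alpha}\to\R^{d-1}$ for $i\in\alpha\in\pi$, such that
\[
\fs\cong\bigoplus_{\alpha\in\pi}\mathfrak{so}(k_\alpha+1,1),\qquad W^+=\bigoplus_{\alpha\in\pi}W_\alpha,\qquad W_\alpha=\{(A_iw)_{i\in\alpha}:w\in\R^{k_\alpha}\}.
\]
The algebra $\fj$ contains $\log a$. Its action on $W^+$ identifies it with the Lie algebra of the product of the groups of linear similarities of the $W_\alpha$.
\item[(iii)] The group $R$ preserves the set
\[
\Sigma=\prod_{\alpha\in\pi}\Sigma_\alpha\subseteq(\partial\bH^d)^m,\qquad\Sigma_\alpha=\{(A_iw)_{i\in\alpha}:w\in\R^{k_\alpha}\cup\{\infty\}\}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The copy has the same $y_0$, so $v\in W^+$ by \eqref{eq:test}. By the chain rule and the ergodic theorem, the conditional probability of the word $\omega_1^n$ given $\cU_0$ is almost surely $e^{-h_Un+o(n)}$. By Lemma \ref{lem:basic}, each value of $x_0$ is compatible with only $O(e^{C_0n})$ words. Since $h_U>C_0$, the conditional law of $x_0$ given $\cU_0$ has no atoms. So $v\neq0$.

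(ii) Let $W_i^\pm$ and $\fs_i$ be the $i$th projections of $W^\pm$ and $\fs$. All coordinates of $v$ are equal, so $W_i^+\neq0$. Suppose that $W_i^-=0$. Then $x_n^{(i)}$ is $\cF_n$-measurable. By Lemma \ref{lem:basic}(iii) and \eqref{eq:eta},
\[
H(\theta_n^{(i)})\leq I(\omega_1^n;\cF_n)+O(1)=o(n).
\]
On the other hand, Lemma \ref{lem:basic} gives $nh_U=H(\omega_1^n\mid\cU_0)\leq H(\theta_n^{(i)})+C_0n+O(1)$. This contradicts $h_U>C_0$, so $W_i^-\neq0$.

In a single coordinate, both $\fn^+$ and $\fn^-$ are naturally copies of $\R^{d-1}$. After rescaling the second identification,
\[
[[p,q],q]=2\langle p,q\rangle q-|q|^2p,\qquad[[q,p],p]=2\langle p,q\rangle p-|p|^2q.
\]
By Lemma \ref{lem:spans}(iii), for $p\in W_i^-$ and $q\in W_i^+$ these vectors lie in $W_i^+$ and $W_i^-$ respectively. Hence $W_i^-=W_i^+$. It follows that $\fs_i$ is the Lie algebra of the M\"obius group of the sphere $W_i^+\cup\{\infty\}$. This is a simple real Lie algebra, and it contains the generator of the dilations.

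A subalgebra of a direct sum of simple Lie algebras that projects onto every summand is a direct sum of diagonals, by Goursat's lemma. That is, $\fs=\bigoplus_{\alpha\in\pi}\fs_\alpha$ for a partition $\pi$, where $\fs_\alpha\subseteq\bigoplus_{i\in\alpha}\fs_i$ projects isomorphically onto each of these $\fs_i$. An isomorphism between the Lie algebras of the M\"obius groups of two spheres is induced by a M\"obius map between the spheres. Our isomorphisms respect the grading, so these maps fix $0$ and $\infty$ and are linear similarities. This proves (ii), and shows that $\Sigma=S\zero$.

(iii) It suffices to show that $\Sigma=\{\xi:\ell(\xi)\subseteq V^+\}$. Both sets are $S$-invariant, and the first is contained in the second. Let $\ell(\xi)\subseteq V^+$. No projection of $S$ fixes $\infty$, so after applying a generic element of $S$ we may assume that all coordinates of $\xi$ are finite. Then $\xi=e^q\zero$, and $q\in W^+$ by \eqref{eq:test}. So $\xi\in\Sigma$.
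\end{proof}

We can now produce the shared subgroups. The passage from almost invariant measures on nearby pairs to an invariant measure on a projective space, used in the next proof, is borrowed from the study of rigid actions; see Ioana and Shalom \cite{IS}.

\begin{lemma}\label{lem:atomic}
The law $\mu$ of $y_0$ has an atom.
\end{lemma}
\begin{proof}
Suppose not. The measure $\mu$ is compactly supported in the orbit $Y=LV^+\cong L/R$, a submanifold of the Grassmannian. For $y\in\supp\mu$ and small $r$, choose $y'$ according to $\mu$ conditioned on the ball $B(y,r)$. Let $\kappa_y^r$ be the law of the line spanned by the orthogonal projection of $y'-y$ to $T_yY$. It is a probability measure on the projective space of $T_yY$.

Choose $l$ so that each of the finitely many values of $\gamma_1$ acts on the Grassmannian as a $\lambda^l$-bi-Lipschitz map. The non-decreasing function
\[
\varphi(n)=-\int\log\mu(B(y,\lambda^{-n}))\,d\mu(y)\leq H([y_0]_{n+O(1)})
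\]
is $o(n)$, so $\liminf_n(\varphi(n+l)-\varphi(n-l))=0$. Hence there is a sequence $r_j\to0$ such that
\begin{equation}\label{eq:folner}
\frac{\mu(B(y,\lambda^lr_j))}{\mu(B(y,\lambda^{-l}r_j))}\longrightarrow1\qquad\text{for $\mu$-almost every }y.
\end{equation}

Fix $\gamma$, and let $\mu_\gamma(\cdot)=\mathbb P(y_0\in\cdot\,,\ \gamma_1=\gamma)$. Since $y_0=\gamma_1y_1$, we have $\mu_\gamma\leq\mu$ and $\mu_\gamma\leq\gamma\mu$. By the Besicovitch differentiation theorem, for $\mu_\gamma$-almost every $y$ the normalized restrictions of $\mu$, $\mu_\gamma$ and $\gamma\mu$ to $B(y,r_j)$ are asymptotically equal in total variation. By \eqref{eq:folner} at $\gamma^{-1}y$, the last of these is asymptotically equal to the normalized restriction of $\gamma\mu$ to $\gamma B(\gamma^{-1}y,r_j)$. As $\gamma$ is smooth, we obtain the weak convergence
\[
\kappa_y^{r_j}-\gamma\kappa_{\gamma^{-1}y}^{r_j}\longrightarrow0\qquad\text{for $\mu_\gamma$-almost every }y.
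\]
Along a subsequence, the measures $\int\kappa_y^{r_j}\,d\mu(y)$ on the projectivized tangent bundle converge weakly to a measure $\int\kappa_y\,d\mu(y)$. They all project to $\mu$, so the convergence persists after multiplication by any bounded measurable function of $y$. Using the densities of $\mu_\gamma$ and $\gamma^{-1}\mu_\gamma$ with respect to $\mu$, we conclude that
\[
\kappa_{y_0}=\gamma_1\kappa_{y_1}\qquad\text{almost surely}.
\]

Consider the measures $\bar\kappa_t=x_t^{-1}\kappa_{y_t}$ on the projective space of $T_{V^+}Y=\mathfrak l/\mathfrak r$. They form a stationary sequence, and $\bar\kappa_t=a^{-t}\bar\kappa_0$ converges. As before, they all equal one non-random measure $\bar\kappa$. Thus $\kappa_{y_0}=x_0\bar\kappa$ almost surely.

A copy of $X$ over $\cP_0$ or over $\cF_0$ has the same $y_0$, by Lemma \ref{lem:spans}(iii). Hence $e^w\bar\kappa=\bar\kappa$ for all $w$ in some basis of $W^+$ and in some basis of $W^-$. Every orbit of a unipotent map on a projective space converges to a fixed point. By Poincar\'e recurrence, $\bar\kappa$ is therefore concentrated on lines annihilated by all these $w$, and hence by $\fs$. Since $\fs$ is semisimple, such a line lifts to an element $\beta\in\mathfrak l\setminus\mathfrak r$ that commutes with $\fs$.

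In particular $\beta$ commutes with $\log a$. So $\beta\in\mathfrak z$ and $\beta f\in\R f$. But then $\beta$ preserves the span $V^+$ of $Sf$, which means that $\beta\in\mathfrak r$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:upper}
We have $h\leq\tau\sum_{\alpha\in\pi}\delta_{k_\alpha}(\alpha)+C_0$.
\end{lemma}
\begin{proof}
Let $y_*=x_*V^+$ be an atom of $\mu$, and let $\Gamma$ be its stabilizer in $G$. By ergodicity, $y_0\in Gy_*$ almost surely. By Lemma \ref{lem:structure}(iii), $\Gamma$ preserves $x_*\Sigma$, and so it preserves each factor of this product. It acts on the factor indexed by $\alpha$ through a group $F_\alpha\leq\Isom(\bH^{k_\alpha+1})$. For every $i\in\alpha$, the group $F_\alpha$ occurs in $G_i$ by means of the embedding with boundary map $x_*^{(i)}\circ A_i$. The homomorphism $\Gamma\to\prod_\alpha F_\alpha$ has finite kernel, since $G$ is discrete.

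Each $F_\alpha$ is non-elementary. Indeed, on the event $y_0=y_*$ we almost surely have $y_n=y_*$, and hence $\theta_n\in\Gamma$, for infinitely many $n>0$. So on this event $x_0^{(i)}(0)=\lim_n\theta_n^{(i)}\bb$ lies in the image of $\Lambda(F_\alpha)$, for $i\in\alpha$. The law of $x_0^{(i)}(0)$ has no atoms, by Lemma \ref{lem:structure}(i). Thus $\Lambda(F_\alpha)$ is infinite, and $\delta(F_\alpha)\leq\delta_{k_\alpha}(\alpha)$.

Given $\epsilon>0$, choose a finite $Q\subseteq G$ with $\mu(Qy_*)\geq1-\epsilon$. With probability at least $1-2\epsilon$, both $y_n$ and $y_0=\theta_ny_n$ lie in $Qy_*$, and then $\theta_n\in Q\Gamma Q^{-1}$. Each coordinate of $\theta_n$ moves $\bb$ by at most $\tau n+O(1)$. So on this event $\theta_n$ takes at most $\exp(\tau n\sum_\alpha\delta(F_\alpha)+o(n))$ values. By Lemma \ref{lem:basic}(ii),
\[
H(\omega_1^n)\leq\tau n\sum_\alpha\delta(F_\alpha)+C_0n+O(\epsilon n)+o(n).
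\]
Divide by $n$, and let first $n\to\infty$ and then $\epsilon\to0$.
\end{proof}

\noindent{\bf The gain in dimension.}
For $x\in L$, let $D(x):\fn^+\to(\R^d)^m$ be the derivative of $q\mapsto xe^q\zero$ at $q=0$. It is injective and depends smoothly on $x$, and $D(xze^p)=D(x)\Ad(z)$. Put
\[
M=D(x_0)|_{W^+},\qquad J=\dim\fj.
\]
The next lemma says that $M$ is spread out in all $J$ available directions, even when a long word is known. Its mechanism is related to the invariance principle of Avila and Viana \cite{AV} and to the commutator argument of Einsiedler and Katok \cite{EK}. Our measure need not have local product structure, and \eqref{eq:forget} serves as a substitute.

\begin{lemma}\label{lem:spread}
We have $H([M]_n\mid\omega_1^{2n})\geq J\tau n-o(n)$.
\end{lemma}
\begin{proof}
The main point is that for every $\epsilon>0$ there is $C_\epsilon$ such that, for all $l\geq1$,
\begin{equation}\label{eq:window}
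\liminf_{n\to\infty}H([M]_n\mid[M]_{n-l},\omega_1^n)\geq(1-\epsilon)J\tau l-C_\epsilon.
\end{equation}
Fix $l$, and put $N=\lambda^{2l}$ and $r=\lambda^{-n}$. In Steps 1--3, implied constants are independent of $l$ unless indicated, and $n$ is large in terms of $l$.

\emph{Step 1: alternating copies.} Form a Markov chain $X=X^0,X^1,\ldots,X^{2N}$ in which $X^{2j-1}$ is a copy of $X^{2j-2}$ over $\cP_n$, and $X^{2j}$ is a copy of $X^{2j-1}$ over $\cF_0$. All these trajectories have the same law and the same word $\omega_1^n$. By Lemma \ref{lem:basic}(i), the initial frame $x_0'$ of any of them satisfies
\[
x_0^{-1}x_0'=e^pze^{r\tilde q}=e^{rq}z'e^{\tilde p}
\]
with all parameters bounded. The pair $(p,z)$ depends only on $x_0'N^+$, so it is unchanged at odd steps. The pair $(q,z')$ depends only on $x_0'N^-$, so it is unchanged at even steps. Moreover, $e^{-rq}e^pz\in N^-z'N^+$, and
\[
e^{-rq}e^p=e^p\exp\big(-rq+r[p,q]-\tfrac r2[p,[p,q]]\big).
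\]
Comparing $Z$-components gives
\begin{equation}\label{eq:commutator}
z'=\exp\big(r[p,q]+O(r^2)\big)z.
\end{equation}
Let $p_j,q_j$ be the parameters $p,q$ of $X^{2j}$, so that $p_0=0$. Then $X^{2j-1}$ has parameters $p_{j-1},q_j$. Put
\[
\zeta=\sum_{j=1}^N[p_{j-1}-p_j,q_j].
\]
Applying \eqref{eq:commutator} along the chain, we see that $X^{2N}$ has $z=\exp(r\zeta+O_N(r^2))$, and hence $z'=\exp(r\zeta+O(r))$. So the value of $M$ for the trajectory $X^{2N}$ is
\begin{equation}\label{eq:Mprime}
M'=D(x_0e^{rq_N})\Ad(z')|_{W^+}=M+rD(x_0)\ad(\zeta)|_{W^+}+O(r).
\end{equation}

\emph{Step 2: independent increments.} Given the earlier members of the chain, the word $\omega_{n+1}^{n+2l}$ of $X^{2j-1}$ has law $\mathbb P(\,\cdot\mid\cP_n)$, evaluated at $X^{2j-2}$. By \eqref{eq:forget} and Pinsker's inequality, the expected total variation distance between this law and $\mathbb P(\,\cdot\mid\omega_1^n)$ tends to zero. The same holds with $X$ in place of $X^{2j-2}$, and these two trajectories share $\omega_1^n$. Analogous statements hold for the word $\omega_{1-2l}^0$ of $X^{2j}$.

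We can therefore couple the chain, one step at a time, with trajectories $\hat X^1,\ldots,\hat X^{2N}$ that have the following properties. They are conditionally independent given $X$. The odd ones are copies of $X$ over $\cP_n$, and the even ones are copies of $X$ over $\cF_0$. With probability $1-o(1)$, for every $j$ the trajectories $\hat X^{2j-1}$ and $X^{2j-1}$ share $\omega_1^{n+2l}$, and the trajectories $\hat X^{2j}$ and $X^{2j}$ share $\omega_{1-2l}^n$.

Write the initial frames of $\hat X^{2j-1}$ and $\hat X^{2j}$ as $x_0e^{r\hat q_j}$ and $x_0e^{\hat p_j}$. Given $X$, the vectors $\hat q_j$ and $\hat p_j$ are independent, with laws $\nu_n^+$ and $\nu_0^-$ respectively. Put $\hat p_0=0$ and
\[
\hat\zeta=\sum_{j=1}^N[\hat p_{j-1}-\hat p_j,\hat q_j]\in\fj,\qquad\hat M=M+rD(x_0)\ad(\hat\zeta)|_{W^+}.
\]
A frame with parameters $p,q$ sends $\zero$ to $x_0e^{rq}\zero$ and $\binf$ to $x_0e^p\binf$. So when the words agree, Lemma \ref{lem:basic}(i) gives $|p_j-\hat p_j|+|q_j-\hat q_j|=O(1/N)$. By \eqref{eq:Mprime}, $|M'-\hat M|=O(r)$ with probability $1-o(1)$, and $|M'-\hat M|=O_N(r)$ always. Consequently, for $t=n$ and $t=n-l$,
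\begin{equation}\label{eq:compare}
H([M']_t\mid X)=H([\hat M]_t\mid X)+O(1).
\end{equation}

\emph{Step 3: the spread of $\hat\zeta$.} The supports of $\nu_0^-$ and $\nu_n^+$ contain $0$ and span $W^-$ and $W^+$. Their covariance forms are thus positive definite on these spaces. By stationarity, there is an event $\mathcal E$, determined by $X$ and of probability at least $1-\epsilon$, on which both forms have a positive lower bound depending only on $\epsilon$.

Condition on $X$. The summands of $\hat\zeta$ are bounded, they have mean zero for $j\geq2$, and non-adjacent ones are independent. So $\E|\hat\zeta|^2=O(N)=O(\lambda^{2l})$. A lattice-valued variable with bounded second moment has bounded entropy, and hence
\begin{equation}\label{eq:coarse}
H([\hat M]_{n-l}\mid X)=O(1).
\end{equation}

Suppose now that $X\in\mathcal E$. Let $\phi$ be a linear functional on $\fj$, and put $\psi(p)=\E e^{\mathrm i\phi([p,\hat q_1])}$. By the definition of $\fj$, the bilinear form $\phi([\cdot,\cdot])$ on $W^-\times W^+$ has norm comparable to $|\phi|$. So there are $c_0,c_\epsilon>0$ such that for $|\phi|\leq c_0$,
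\[
\E|\psi(\hat p_1-\hat p_2)|^2=\E\cos\phi([\hat p_1-\hat p_2,\hat q_1-\hat q_2])\leq1-c_\epsilon|\phi|^2.
\]
Condition further on all the $\hat p_j$, and then keep only the factors with $j$ even, which are independent. This gives
\[
|\E e^{\mathrm i\phi(\hat\zeta)}|\leq\E\prod_{j=1}^N|\psi(\hat p_{j-1}-\hat p_j)|\leq(1-c_\epsilon|\phi|^2)^{\lfloor N/2\rfloor/2}.
\]
Esseen's concentration inequality \cite[Lemma 7.17]{TV} bounds the probability of any unit ball by a constant times the integral of the modulus of the characteristic function over $\{|\phi|\leq c_0\}$. Thus
\[
\sup_{w\in\fj}\mathbb P(|\hat\zeta-w|\leq1\mid X)=O_\epsilon(N^{-J/2})=O_\epsilon(\lambda^{-Jl})\qquad\text{on }\mathcal E.
\]
By Lemma \ref{lem:structure}(ii), the linear map $w\mapsto D(x_0)\ad(w)|_{W^+}$ is uniformly bi-Lipschitz on $\fj$. Therefore
\begin{equation}\label{eq:fine}
H([\hat M]_n\mid X)\geq(1-\epsilon)J\tau l-O_\epsilon(1).
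\end{equation}
The pairs $(M,\omega_1^n)$ and $(M',\omega_1^n)$ have the same law, so
\[
H([M]_n\mid[M]_{n-l},\omega_1^n)\geq H([M']_n\mid X)-H([M']_{n-l}\mid X).
\]
Now \eqref{eq:window} follows from \eqref{eq:compare}, \eqref{eq:coarse} and \eqref{eq:fine}.

\emph{Step 4: summing over scales.} Let $\Phi(n)=H([M]_n\mid\omega_1^n)$. The $\sigma$-algebra $\cP_n$ determines $x_0$ up to $O(\lambda^{-n})$. So for all $n,l\geq1$,
\begin{equation}\label{eq:loss}
\begin{split}
\Phi(n)-H([M]_n\mid\omega_1^{n+l})&=I([M]_n;\omega_{n+1}^{n+l}\mid\omega_1^n)\\
&\leq H([M]_n\mid\cP_n)+I(\omega_{n+1}^{n+l};\cP_n\mid\omega_1^n)\leq O(1)+\eta(l).
\end{split}
\end{equation}
Together with \eqref{eq:window}, this gives
\[
\liminf_{n\to\infty}\big(\Phi(n+l)-\Phi(n)\big)\geq(1-\epsilon)J\tau l-O_\epsilon(1)-\eta(l).
\]
Sum along progressions of step $l$, and let first $l\to\infty$ and then $\epsilon\to0$. We get $\Phi(n)\geq J\tau n-o(n)$. The lemma follows from \eqref{eq:loss} with $l=n$.
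\end{proof}

\begin{lemma}\label{lem:gain}
Let $b=\sum_{\alpha\in\pi}k_\alpha-\min_{\alpha\in\pi}k_\alpha$. Then $h-h_U\geq b\tau$.
\end{lemma}
\begin{proof}
Let $X'$ be a copy of $X$ over $\cU_n$, and let $\Omega$ be its word $\omega_{n+1}^{2n}$. Then $H(\Omega\mid X)=nh_U$, and so
\begin{equation}\label{eq:info}
I([M]_n;\Omega\mid\omega_1^{2n})\leq H(\Omega)-H(\Omega\mid X)=n(h-h_U)+o(n).
\end{equation}
We claim that
\begin{equation}\label{eq:remaining}
H([M]_n\mid\omega_1^{2n},\Omega)\leq(J-b)\tau n+o(n).
\end{equation}
By Lemma \ref{lem:spread}, the claim implies that the left side of \eqref{eq:info} is at least $b\tau n-o(n)$, which proves the lemma.

Put $r=\lambda^{-n}$. We have $x_0'=x_0e^{rv}$, where $|v|\leq1$, all coordinates of $v$ are equal, and the law of $v$ is independent of $n$. By Lemma \ref{lem:structure}(i), $v\in W^+\setminus\{0\}$ almost surely. The words $\omega_1^{2n}$ and $\Omega$ determine both $x_0(\zero)$ and
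\[
x_0'(\zero)=x_0(\zero)+rMv+O(r^2)
\]
up to $O(r^2)$. Hence they determine $Mv$ up to $O(r)$. By Lemma \ref{lem:spans}(ii), we may also condition on $[y_0]_n$, at a cost of $o(n)$ in entropy.

Fix these data, and a frame $\tilde x\in K$ that is a possible value of $x_0$ for them. Let $R_0$ be the stabilizer of $\zero$ in $R$. The map $xR_0\mapsto(xV^+,x(\zero))$ is an injective immersion of $L/R_0$, so it is bi-Lipschitz on compact sets. Hence $x_0$ lies within $O(r)$ of $\tilde xg$ for some $g$ in a fixed compact subset of $R_0$. By Lemma \ref{lem:structure}(iii), the derivative of $g$ at $\zero$ acts on $T_{\zero}\Sigma=\bigoplus_\alpha W_\alpha$ by a tuple $T=(T_\alpha)$ of linear similarities. Thus
\[
M=D(\tilde x)\circ T+O(r),
\]
where $T$ ranges over a compact subset of a Lie group of dimension $J$, and $Tv$ is known up to $O(r)$.

Let $\epsilon>0$ and suppose that $|v|\geq\epsilon$. Choose a part $\alpha_0$ with $k_{\alpha_0}$ minimal, and specify $T_{\alpha_0}$ up to $r$. This determines the $W_{\alpha_0}$-component of $v$ up to $O(r)$. It therefore determines all of $v$ up to $O(r)$, because the coordinates of $v$ are equal. For each $\alpha\neq\alpha_0$, the similarity $T_\alpha$ must now send a known vector, of length at least a constant times $\epsilon$, to another known vector, up to $O(r)$. So $T_\alpha$ lies within $O_\epsilon(r)$ of a coset of the stabilizer of a non-zero vector. This stabilizer has codimension $k_\alpha$ in the group of linear similarities of $W_\alpha$.

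It follows that on the event $|v|\geq\epsilon$ the data leave $O_\epsilon(r^{-(J-b)})$ possibilities for $[M]_n$. Hence
\[
H([M]_n\mid\omega_1^{2n},\Omega)\leq(J-b)\tau n+O\big(n\,\mathbb P(|v|<\epsilon)\big)+O_\epsilon(1)+o(n).
\]
Letting $\epsilon\to0$ proves \eqref{eq:remaining}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:measure}, \ref{lem:gain} and \ref{lem:upper},
\[
s\tau\leq h_U\leq h-b\tau\leq\tau\Big(\min_{\alpha\in\pi}k_\alpha-\sum_{\alpha\in\pi}\big(k_\alpha-\delta_{k_\alpha}(\alpha)\big)\Big)+C_0\leq\Delta\tau+C_0.
\]
This contradicts \eqref{eq:lambda}. So \eqref{eq:uniform} holds for some $C$.
\end{proof}

\begin{remark}
Uniform radiality was used to keep the frames $x_t$ in a compact set. For groups with cusps, Theorem \ref{thm:main} therefore says nothing about limit points whose rays make unbounded excursions. To include them one would have to control the escape of mass in Lemma \ref{lem:measure}.
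\end{remark}

\begin{remark}
Theorem \ref{thm:main} computes a supremum over all positions, and the subgroup in Corollary \ref{cor:two} is accordingly shared only up to conjugacy. We do not know whether the conjugation is needed. For instance, let $G_1,G_2$ be convex cocompact Fuchsian groups with
\[
\dim_H\big(\Lambda(G_1)\cap\Lambda(G_2)\big)>\max\big(0,\delta(G_1)+\delta(G_2)-1\big).
\]
Must $G_1\cap G_2$ itself be non-elementary?
\end{remark}

\begin{thebibliography}{99}

\bibitem{Anderson} J. W. Anderson, \emph{Limit set intersection theorems for Kleinian groups and a conjecture of Susskind}, Comput. Methods Funct. Theory \textbf{14} (2014), 453--464.

\bibitem{Austin} T. Austin, \emph{A new dynamical proof of the Shmerkin--Wu theorem}, J. Mod. Dyn. \textbf{18} (2022), 1--11.

\bibitem{AV} A. Avila and M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. \textbf{181} (2010), 115--178.

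\bibitem{BJ} C. J. Bishop and P. W. Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. \textbf{179} (1997), 1--39.

\bibitem{CS} E. Corso and P. Shmerkin, \emph{Dynamical self-similarity, $L^q$-dimensions and Furstenberg slicing in $\R^d$}, preprint, 2024.

\bibitem{DS} T. Das and D. Simmons, \emph{Intersecting limit sets of Kleinian subgroups and Susskind's question}, arXiv:1802.07654.

\bibitem{DSU} T. Das, D. Simmons, and M. Urba\'nski, \emph{Geometry and dynamics in Gromov hyperbolic metric spaces}, Math. Surveys Monogr., vol. 218, Amer. Math. Soc., 2017.

\bibitem{Dufloux} L. Dufloux, \emph{Projections of Patterson--Sullivan measures and the Mohammadi--Oh dichotomy}, arXiv:1605.02100.

\bibitem{EK} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. \textbf{56} (2003), 1184--1221.

\bibitem{Furstenberg} H. Furstenberg, \emph{Intersections of Cantor sets and transversality of semigroups}, Problems in analysis, Princeton Univ. Press, 1970, pp. 41--59.

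\bibitem{IS} A. Ioana and Y. Shalom, \emph{Rigidity for equivalence relations on homogeneous spaces}, Groups Geom. Dyn. \textbf{7} (2013), 403--417.

\bibitem{Kahane} J.-P. Kahane, \emph{Sur la dimension des intersections}, Aspects of mathematics and its applications, North-Holland, 1986, pp. 419--430.

\bibitem{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms. I}, Ann. of Math. (2) \textbf{122} (1985), 509--539.

\bibitem{Maskit} B. Maskit, \emph{Intersections of component subgroups of Kleinian groups}, Discontinuous groups and Riemann surfaces, Ann. of Math. Stud., vol. 79, Princeton Univ. Press, 1974, pp. 349--367.

\bibitem{Mattila} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge Univ. Press, 1995.

\bibitem{Shmerkin} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. (2) \textbf{189} (2019), 319--391.

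\bibitem{SU} P. Shmerkin and S. Usuki, \emph{Markov-driven self-similar measures and non-homogeneous slicing}, arXiv:2611.00962.

\bibitem{Susskind} P. Susskind, \emph{Kleinian groups with intersecting limit sets}, J. Analyse Math. \textbf{52} (1989), 26--38.

\bibitem{SS} P. Susskind and G. A. Swarup, \emph{Limit sets of geometrically finite hyperbolic groups}, Amer. J. Math. \textbf{114} (1992), 233--250.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive combinatorics}, Cambridge Univ. Press, 2006.

\bibitem{Wu} M. Wu, \emph{A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets}, Ann. of Math. (2) \textbf{189} (2019), 707--751.

\end{thebibliography}

\end{document}
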